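# Rigidity of Quantum Groups at Roots of Unity and in Families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple, simply connected algebraic group. We study rigid monoidal highest weight categories over a local ring whose costandard objects multiply like the Weyl characters of $G$. Semisimplicity is not assumed. We prove that every braided category of this kind comes from Lusztig's quantum group at a single parameter $q$, up to extension of scalars and a twist by the centre. There is no restriction on the type, the characteristic or the order of $q$. Outside a few small cases no braiding is needed. It follows that the second parameter of a Langlands interpolating quantum group yields no new tensor category and no new $R$-matrix, even at the root of unity where the dual group appears.

## 1. Introduction

Let $G$ be a simple, simply connected group with weight lattice $P$, root lattice $Q$ and lacing number $r$. For every commutative ring $R$ and every $q\in R^\times$, Lusztig's quantum group [Lu] gives a tensor category $\mathrm{Rep}_q(G)$. For $q=1$ it is the category of representations of $G$ over $R$. For $q=\varepsilon=e^{i\pi/r}$ the quantum Frobenius morphism brings in the Langlands dual group [Lu, Mc].

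Frenkel and Hernandez [FH] proposed to explain this duality by algebras depending on two parameters. Bouayad [Bo] constructed formal versions of them in rank one and showed that they are trivial deformations of associative algebras. He asked whether they carry a coproduct, or at least a tensor structure on their representations, and $R$-matrices leading to new knot invariants. This raises a general question: which tensor categories resemble $\mathrm{Rep}(G)$, and how do they vary in families? To say anything about Langlands duality, the answer must cover non-semisimple points such as $q=\varepsilon$.

We say that a rigid monoidal highest weight category is *of type $G$* if its costandard objects $\nabla_\lambda$ are indexed by the dominant weights, are dual to the standard objects, and have tensor products filtered by costandard objects with the classical multiplicities. Over a ring we work with its category $\mathcal T$ of tilting objects (Definition 2.4). Examples are the categories $\mathrm{Tilt}_q(G)^\Phi$ of tilting modules, with associator multiplied by a 3-cocycle $\Phi$ on $P/Q$.

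A category of type $G$ over a field is *tame* if
$$\mathrm{Hom}(\nabla_{n\omega_i},\nabla_{n\omega_i-\alpha_i})=0$$
for $n=2$ and all $i$, and also for $n=3$ when $\alpha_i$ is the short simple root of $G_2$. For Lusztig's category this means $[n]_{q_i}\ne0$. It can fail only if $q^2$ has order $2,3,4$ or $6$, or if $q^2=1$ in characteristic $2$ or $3$.

**Theorem 1.1.** *Let $R$ be a local ring in which every non-constant monic polynomial has a root, and let $\mathcal T$ be a category of type $G$ over $R$. Assume one of the following:*

- *(a) $\mathcal T$ is braided;*
- *(b) the special fibre of $\mathcal T$ is tame;*
- *(c) the special fibre of $\mathcal T$ is braided and $2r\in R^\times$.*

*Then there are $q\in R^\times$, $\Phi\in Z^3(P/Q,R^\times)$ and a monoidal equivalence $\mathcal T\simeq \mathrm{Tilt}_q(G)^\Phi$ preserving each $\nabla_\lambda$. In case (a) it carries the braiding to the standard $R$-matrix multiplied by a function on $(P/Q)^2$.*

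Every local ring has a faithfully flat local extension $R$ of this kind, and every algebraically closed field is such a ring. So the theorem characterizes quantum groups at roots of unity and algebraic groups in characteristic $p$ (Corollary 7.1). It also determines their deformations in any number of parameters (Corollary 7.2). We do not settle the cases where (a), (b) and (c) all fail.

Drinfeld [Dr] classified the braided formal deformations at $q=1$ in characteristic zero. Kazhdan and Wenzl [KW] recovered semisimple categories of type $A$ from their fusion rules. Further cases are due to Tuba and Wenzl [TW], Copeland and Edie-Michell [CE], and Martirosyan and Wenzl [MW]. These works concern semisimple categories, whereas our subject is the non-semisimple case and families. For $SL_2$, Theorem 1.1 is essentially the universal property of the Temperley–Lieb category; compare [Os].

Several ideas are borrowed. The functor of Section 3, and the use of components of weight $\lambda+\mu-\alpha_i$ to produce Chevalley generators, come from Kazhdan–Lusztig [KL] and Neshveyev–Tuset [NT], who apply them to an explicitly known associator. Step 1 of Proposition 4.1 is in the spirit of Jantzen's determinant computations. Lemma 6.1 is modelled on Lusztig's construction of the quasi-$R$-matrix.

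The article is organized as follows.

- Section 2 defines categories of type $G$ and their rank one quotients.
- Section 3 attaches weight spaces to their objects.
- Section 4 identifies the rank one quotients. The main technical point is Proposition 4.1.
- Section 5 constructs an action of the quantum group with divided powers.
- Section 6 proves Theorem 1.1.
- Section 7 draws the consequences for Langlands interpolation.

## Conventions

The ring $R$ is as in Theorem 1.1, with residue field $k$. In particular $R^\times$ is divisible. Modules are $P$-graded and free of finite rank over $R$. Monoidal categories are treated as strict.

We write $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$, $\lambda^*=-w_0\lambda$ and $\mathrm{ht}\,\lambda=\langle\lambda,2\rho^\vee\rangle$. We put $d_i=(\alpha_i,\alpha_i)/2$, with $d_i=1$ for short roots. A weight is *deep* if all its coordinates are large enough, the bound depending on the objects considered.

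## 2. Categories of Type $G$

### 2.1 Quantum groups

Put $q_i=q^{d_i}$. An object of $\mathrm{Rep}_q(G)$ carries divided power operators $e_i^{(n)},f_i^{(n)}$, and $K_i$ acts by $q_i^{\eta_i}$ in weight $\eta$. On tensor products $f_i$ acts by $f_i\otimes1+K_i^{-1}\otimes f_i$ and $e_i$ by $1\otimes e_i+e_i\otimes K_i$. Let $\Delta^q_\lambda$ and $\nabla^q_\lambda$ be the Weyl and dual Weyl modules, with top vector $v_\lambda$ and top covector $v_\lambda^*$. A module filtered by each of these two families is *tilting*.

We use the following facts, for $G$ and for its Levi subgroups ([Lu, Chapters 23, 27, 31, 32], [Ka], [Ry]).

- A singular vector, meaning a non-zero weight vector killed by all $e_i^{(n)}$ with $n>0$, has dominant weight. The module $\Delta^q_\lambda$ represents singular vectors of weight $\lambda$. It is generated by $v_\lambda$ under the $f$'s, with relations $f_i^{(n)}v_\lambda=0$ for $n>\lambda_i$.
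- The subspaces $M\otimes v_\lambda$ and $v_\lambda\otimes M$ generate $M\otimes\Delta_\lambda^q$ and $\Delta^q_\lambda\otimes M$. Dually, $1\otimes v^*_\lambda$ is non-zero on every non-zero $e$-stable submodule of $M\otimes\nabla^q_\lambda$.
- $\mathrm{Ext}^n(\Delta^q_\lambda,\nabla^q_\mu)$ is $R$ if $\lambda=\mu$ and $n=0$, and is zero otherwise. Tensor products of Weyl modules have Weyl filtrations.
- Every module is a quotient of a sum of modules $\Delta^q_\lambda\otimes\Delta^q_\mu$.
- After choosing a root of $q$, there is a braiding $\mathcal R$ with $\mathcal R(v_\lambda\otimes v_\mu)=q^{(\lambda,\mu)}v_\mu\otimes v_\lambda$.

**Lemma 2.1.** *Let $M$ be a module over the rank one quantum group at $i$, and let $y\in\mathrm{End}(M)$ have weight $\beta$ and commute with all $e_i^{(n)}$. If $\beta_i<0$, then $y=0$. If $\beta_i=a\ge0$, then $\sum_t(-1)^tf_i^{(a+1-t)}yf_i^{(t)}=0$. Symmetrically, an operator with $\beta_i>0$ that commutes with all $f_i^{(n)}$ is zero.*

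*Proof.* If $y\neq0$, it is singular for the adjoint action. The sum is $\mathrm{ad}(f_i^{(a+1)})y$. ∎

**Lemma 2.2.** *Suppose a module $M$ carries, for each $i$, an action of the rank one quantum group with parameter $q_i$, and that $e_i^{(a)}$ commutes with $f_j^{(b)}$ for $i\ne j$. Then $M\in\mathrm{Rep}_q(G)$.*

*Proof.* Let $y$ be a homogeneous polynomial in the symbols $f_j^{(b)}$ that vanishes in Lusztig's integral form. On each weight space the given relations rewrite $e_i^{(n)}y$ as $ye_i^{(n)}+\sum_{t<n}y_te_i^{(t)}$, with $y_t$ of smaller degree. By the triangular decomposition the $y_t$ also vanish in the integral form. By induction they act by zero on $M$. So $y$ acts by zero, by Lemma 2.1. The same argument applies to the $e$'s, and the triangular decomposition shows that there are no other relations. ∎

**Lemma 2.3.** *There are arbitrarily deep $\lambda$ for which $\Delta^q_\lambda\to\nabla^q_\lambda$ is an isomorphism.*

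*Proof.* We may assume $R=k$. Put $h_\alpha=\langle\lambda+\rho,\alpha^\vee\rangle$. The Jantzen sum formula holds for all $k$ and $q$ [AK]. It shows that $\Delta^q_\lambda$ is simple if
$$\sum_{\alpha>0}\ \sum_{0<n<h_\alpha}\mathrm{ord}_q([n]_\alpha)\,\mathrm{ch}(\lambda-n\alpha)=0 .$$
Here $\mathrm{ch}$ is the Weyl character and $\mathrm{ord}_q$ is the order of vanishing at $q$. If $q$ is not a root of unity, all these orders are zero.

Otherwise let $\ell_\alpha$ be the order of $q^{(\alpha,\alpha)}$. The lattice $P_\ell=\sum\mathbb Z\ell_{\alpha_i}\omega_i$ is stable under the Weyl group and contains every $\ell_\alpha\alpha$. Take $\lambda+\rho=N\sum\ell_{\alpha_i}\omega_i$, where $N$ is a power of the characteristic, or any positive integer in characteristic zero. Then $N\ell_\alpha$ divides $h_\alpha$.

If $N\ell_\alpha\nmid n$, the terms for $n$ and $h_\alpha-n$ cancel. If $N\ell_\alpha\mid n$, then $\lambda+\rho-n\alpha\in NP_\ell$ is shorter than $\lambda+\rho$, which is a shortest regular element of $NP_\ell$. So this term vanishes. ∎

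### 2.2 Definition

Let $\mathcal T$ be an $R$-linear, additive, idempotent complete, rigid monoidal category, and put $D=K^b(\mathcal T)$. Suppose objects $\Delta_\lambda,\nabla_\lambda\in D$ are given for $\lambda\in P^+$. For $S\subset P$, let $D_S$ be the triangulated subcategory generated by the $\nabla_\mu$ with $\mu\in S\cap P^+$. An object is *$\nabla$-filtered* if it is an iterated extension of objects $\nabla_\mu$.

**Definition 2.4.** The category $\mathcal T$ is *of type $G$* if the following hold.

1. $\mathrm{Hom}(\Delta_\lambda,\nabla_\mu[n])$ is free of rank one if $\lambda=\mu$ and $n=0$, and is zero otherwise. The cone of a generator $\iota:\Delta_\lambda\to\nabla_\lambda$ lies in $D_{<\lambda}$.
2. The objects of $\mathcal T$ are $\nabla$-filtered. For each $\lambda$, one of them has the factor $\nabla_\lambda$ once and all its other factors lower.
3. $\nabla_0=\mathbf 1$, and both duals of $\nabla_\lambda$ are isomorphic to $\Delta_{\lambda^*}$.
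4. $\nabla_\lambda\otimes\nabla_\mu$ is $\nabla$-filtered, with the multiplicities of $\mathrm{ch}(\lambda)\mathrm{ch}(\mu)$.

These axioms are preserved by reversing arrows or tensor products. They are also preserved by base change followed by idempotent completion. The *special fibre* is the base change to $k$.

We use the usual formalism of highest weight categories [Be, Ro]. If $S$ is a lower set, then $D_S$ is also generated by the $\Delta_\mu$ with $\mu\in S$. A $\nabla$-filtered object $N$ has an exact functorial truncation $N_S\to N$, through which every morphism from $D_S$ factors uniquely. Its layer at $\lambda$ is $\nabla_\lambda\otimes\mathrm{Hom}(\Delta_\lambda,N)$. Over a field, $D$ has a $t$-structure whose heart is a highest weight category with these standard and costandard objects.

Choose generators $m:\nabla_\lambda\otimes\nabla_\mu\to\nabla_{\lambda+\mu}$ and $s:\Delta_{\lambda+\mu}\to\Delta_\lambda\otimes\Delta_\mu$ with $m(\iota\otimes\iota)s=\iota$. From now on we omit $\iota$ from formulas.

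The failure of $m$ to be associative is a class
$$\Omega\in H^3(P^+,R^\times)=\mathrm{Hom}(\Lambda^3P,R^\times).$$
If $\Omega=1$, we can rescale so that $m$ is associative and $s$ is coassociative.

### 2.3 Rank one quotients

Fix $i$. For a coset $\Gamma\in P/\mathbb Z\alpha_i$, let ${\le}\Gamma$ be the lower set generated by $\Gamma$, and let ${<}\Gamma$ be the complement of $\Gamma$ in it. Define the monoidal category
$$\mathcal L_i=\bigoplus_\Gamma D_{\le\Gamma}/D_{<\Gamma}.$$
For $\kappa\in\Gamma$, morphisms out of $\Delta_\kappa$ or into $\nabla_\kappa$ are the same in $D_{\le\Gamma}$ and in $\mathcal L_i$. Multiplicities in $\mathcal L_i$ are those of the rank one Levi subgroup $L_i$. For $\nabla$-filtered $N$ we put $N_\Gamma=N_{\le\Gamma}/N_{<\Gamma}$.

For $T,T'\in\mathcal T\cap D_{\le\Gamma}$, the morphisms $T\to T'[n]$ in $\mathcal L_i$ form the module $\mathrm{Hom}(T,T'_\Gamma[n])$. It vanishes for $n\neq0$. For $n=0$ it is $\mathrm{Hom}(T,T')$ modulo morphisms factoring through $\mathcal T\cap D_{<\Gamma}$. So $\mathcal L_i$ is, monoidally, the homotopy category of its tilting objects.

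## 3. Definition of the Weight Functor

In this section we recover weight spaces from the tensor product. For $X\in D$ put
$$H_X(\kappa,\mu)=\mathrm{Hom}(\Delta_\kappa,X\otimes\nabla_\mu).$$
Morphisms $\phi:\Delta_{\kappa'}\to\Delta_\kappa\otimes Y$ and $\psi:\nabla_\mu\otimes Y\to\nabla_{\mu'}$ define an operator
$$[\psi|\phi]:H_X(\kappa,\mu)\to H_X(\kappa',\mu'),\qquad x\mapsto(1\otimes\psi)(x\otimes1)\phi .$$
Sums and composites of such operators have the same form. Taking $Y=\nabla_\nu$ gives $T_\nu=[m|s]$. The operator $T_{\nu'}T_\nu$ is a unit multiple of $T_{\nu+\nu'}$, and equals it if $m$ is associative.

A $\nabla$-filtered object $X$ has a character. Let $X^{\rm cl}$ be the complex representation of $G$ with that character. By [PRV], $H_X(\mu+\eta,\mu)$ is free of rank
$$\dim\{v\in X^{\rm cl}_\eta:\ e_j^{\mu_j+1}v=0\text{ for all }j\}.\tag{3.1}$$

**Lemma 3.1.** *Let $X,X'$ be $\nabla$-filtered. The truncations of $X'\otimes\nabla_\mu$ by height filter $H_{X\otimes X'}(\kappa,\mu)$, with associated graded*
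$$\bigoplus_\xi H_X(\kappa,\xi)\otimes H_{X'}(\xi,\mu).$$
*If $Y$ is $\Delta_\nu$ or $\nabla_\nu$, then $[\psi|\phi]$ raises the filtration by $\mathrm{ht}\,\nu$ and induces $[m|\phi]\otimes[\psi|s]$.*

*Proof.* The first claim follows from exactness. Let $N$ be the truncation at height $n$. The morphism $N\otimes Y\to X'\otimes\nabla_{\mu'}$ factors through the truncation at height $n+\mathrm{ht}\,\nu$. On top layers it is the product of $m:\nabla_\xi\otimes Y\to\nabla_{\xi+\nu}$ with a linear map on multiplicity spaces. Composing with $s$ identifies this map with $[\psi|s]$. ∎

**Proposition 3.2.** *If $X$ is $\nabla$-filtered and $\mu$ is deep, then every $T_\nu$ is bijective on $H_X(\mu+\eta,\mu)$.*

*Proof.* By Nakayama's lemma we may assume $R=k$. Let $w_\eta(X)$ be the dimension of the direct limit of the spaces $H_X(\mu+\eta+n\rho,\mu+n\rho)$ under $T_\rho$. It does not depend on $\mu$, since the $T$'s commute up to units. By (3.1), $w_\eta(X)\le\dim X^{\rm cl}_\eta$.

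The function $w=\sum_\eta w_\eta$ is additive on filtrations, satisfies $w(\nabla_\lambda)\ge1$, and is multiplicative by Lemma 3.1. So $w(X)^n$ is at least the number of $\nabla$-factors of $X^{\otimes n}$. By Weyl's dimension formula this number is at least $(\dim X^{\rm cl})^n$ divided by a polynomial in $n$. Hence $w_\eta(X)=\dim X_\eta^{\rm cl}$ for all $\eta$.

Therefore all powers of $T_\rho$ are bijective on $H_X(n\rho+\eta,n\rho)$ for some $n$. For $\mu\in n\rho+P^+$, each $T_\nu$ is a middle factor of such a power, between spaces whose dimension is no larger. ∎

Once $m$ is associative, we define the *weight functor*
$$W(X)=\bigoplus_\eta\ \varinjlim_\mu H_X(\mu+\eta,\mu).$$
It is exact on $\nabla$-filtered objects and preserves characters. By Lemma 3.1, $W(X\otimes X')$ is filtered by the height of the second weight, with associated graded $W(X)\otimes W(X')$.

## 4. Properties of the Rank One Quotients

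We now identify $\mathcal L_i$. Write $\alpha=\alpha_i$, $\omega=\omega_i$, $P_0=\{\zeta\in P:\zeta_i=0\}$ and $P_0^+=P_0\cap P^+$. Put $\delta=2\omega-\alpha$, which lies in $P_0^+$.

In $\mathcal L_i$ the morphism $\iota$ is invertible when $\lambda_i\le1$, and $m$ is invertible when $\lambda_i\mu_i=0$. In the second case $\sigma=m_{\mu,\lambda}^{-1}m_{\lambda,\mu}$ exchanges the two factors. The two sides of the Yang–Baxter equation for $\sigma$ differ by $\Omega$.

Put $V=\nabla_\omega$, and $Z_\zeta=\nabla_\zeta$ for $\zeta\in P_0^+$. Choose generators $\cup:Z_\delta\to V\otimes V$ and $\cap:V\otimes V\to Z_\delta$ in $\mathcal L_i$. Since the relevant morphism spaces have rank one, there are scalars with
$$\cap\cup=d,\qquad(1\otimes\cap)(\cup\otimes1)=z\sigma,\qquad(\cap\otimes1)(1\otimes\cup)=z'\sigma,\tag{4.1}$$
$$\sigma(1\otimes\cup)=\gamma(\zeta)(\cup\otimes1)\sigma,\qquad\sigma(1\otimes\cap)=\gamma'(\zeta)(\cap\otimes1)\sigma.\tag{4.2}$$
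In (4.2), $\sigma$ moves $Z_\zeta$ from left to right, one factor at a time. The scalars $\gamma(\zeta),\gamma'(\zeta)$ are units, since both sides are generators.

### 4.1 Zigzags

Duality exchanges highest and lowest weights, so $\mathcal L_i$ does not obviously inherit anything from the rigidity of $\mathcal T$. The next proof carries information from the top of a weight polytope to its bottom by convexity.

**Proposition 4.1.** *The scalars $z$ and $z'$ are units.*

*Proof.* We may assume $R=k$. Reversing arrows exchanges $z$ and $z'$, so it suffices to show $z'\ne0$. The objects $X,X',M$ below are $\nabla$-filtered.

*Step 1: a comparison map.* If all factors of $M$ lie in one coset $\Gamma'$, put $M\circ V=(M\otimes V)_{\Gamma'+\omega}$. This is a quotient of $M\otimes V$. For $\kappa\in\Gamma+\omega$, the morphism $(X\otimes M)_{\le\Gamma}\otimes V\to X\otimes(M\circ V)$ induces
$$\Lambda_X(\kappa,M):\mathrm{Hom}(\Delta_\kappa,(X\otimes M)_\Gamma\circ V)\to\mathrm{Hom}(\Delta_\kappa,X\otimes(M\circ V)).$$
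Both sides are exact in $X$ and in $M$. Write $\Lambda_X(\kappa,\mu)$ when $M=\nabla_\mu$.

We always assume that $\mu_j$ is large for $j\ne i$. By (3.1) all multiplicities are then those of $L_i$. In particular $\Lambda_X(\kappa,\mu)$ is a square matrix.

Filter $X'\otimes\nabla_\mu$ by cosets. Then $\Lambda_{X\otimes X'}(\kappa,\mu)$ is block triangular. Its diagonal block at a layer $M$ is $\Lambda_X(\kappa,M)$ followed by $\mathrm{Hom}(\Delta_\kappa,X\otimes g)$. Here $g$ is the morphism from $M\circ V$ to the corresponding layer of $X'\otimes(\nabla_\mu\circ V)$, and it induces $\Lambda_{X'}(\xi,\mu)$ on $\mathrm{Hom}(\Delta_\xi,-)$. Hence $\Lambda_{X\otimes X'}(\kappa,\mu)$ is singular exactly when, for some $\xi$,
$$\begin{aligned}&\Lambda_X(\kappa,\xi)\text{ is singular and }H_{X'}(\xi,\mu)\ne0,\quad\text{or}\\&H_X(\kappa,\xi)\neq0\text{ and }\Lambda_{X'}(\xi,\mu)\text{ is singular.}\end{aligned}\tag{4.3}$$

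*Step 2: two invertible cases.* If $X=\nabla_\lambda$ and $\kappa\in\lambda+\mu+\omega+\mathbb Z\alpha$, both sides equal $\mathrm{Hom}(\Delta_\kappa,X\otimes\nabla_\mu\otimes V)$. So $\Lambda_X(\kappa,\mu)$ is invertible.

It is also invertible, for any $X$, when $\mu$ is deep. Indeed, its target is an extension of $H_X(\kappa,\mu+\omega)$ by $H_X(\kappa,\mu+\omega-\alpha)$. By Proposition 3.2, the elements $(x\otimes1)s$ with $x\in H_X(\kappa-\omega,\mu)$ map onto the quotient.

For the subspace, write $\mu=\mu_0+\nu$ with $\mu_0,\nu$ deep, and let $u:\Delta_{\nu+\omega-\alpha}\to\nabla_\nu\otimes V$ be a generator. For $x_0\in H_X(\kappa-\nu-\omega+\alpha,\mu_0)$, the morphism $(1\otimes m\otimes1)(x_0\otimes u)s$ defines an element of the source. Its image lies in the subspace, where it equals
$$T_{\nu+\omega-\alpha}x_0\ \otimes\ (m\otimes1)(1\otimes u)s .$$
The second factor is non-zero by Proposition 3.2 for the reversed tensor product. The first factors span, by Proposition 3.2 itself. So $\Lambda_X(\kappa,\mu)$ is surjective.

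*Step 3: convexity.* Let $B_X$ be the set of pairs $(\kappa,\mu)$ for which $\Lambda_X(\kappa+\zeta,\mu+\zeta)$ is singular along some sequence of $\zeta\in P_0$ with $\zeta_j\to\infty$ for all $j\neq i$. By Step 2 it is finite modulo $P_0$. By exactness it depends only on the character of $X$. We show that it is empty.

For a real linear form $\theta$ on $P$ with $\theta(\alpha)\ge0$, put $\bar\theta=(\theta+s_i\theta)/2$. Let $h_X(\theta)$ be the maximum of $\theta$ on the weights of $X^{\rm cl}$. Define
$$n_X(\theta)=\max_{(\kappa,\mu)\in B_X}\big(\theta(\kappa)-\bar\theta(\mu+\omega)\big)-h_X(\theta),\qquad \epsilon_X(\theta)=h_X(\theta)-h_X(\bar\theta),$$
with $\max\emptyset=-\infty$.

Fix $\xi$. By the Clebsch–Gordan rule for $L_i$, the maximum of $\theta(\kappa-\xi)$ subject to $H_X(\kappa,\xi)\ne0$ is $h_X(\theta)$. The maximum of $\bar\theta(\xi-\mu)$ subject to $H_{X'}(\xi,\mu)\ne0$ is $h_{X'}(\bar\theta)$. So (4.3) gives
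$$n_{X\otimes X'}=\max(n_X-\epsilon_{X'},\,n_{X'}).$$
The left side is symmetric in $X$ and $X'$, so it is at least $n_X$. Thus
$$n_X(\theta)\le n_{X'}(\theta)\quad\text{whenever }\epsilon_{X'}(\theta)>0.\tag{4.4}$$

The function $t\mapsto h_X(\bar\theta+t\alpha^\vee)$ is convex and even. So, for $\theta(\alpha)>0$, we have $\epsilon_X(\theta)>0$ as soon as its slopes at $\theta$ are non-zero. This always holds for $X=\nabla_\rho$. By (4.4) it is enough to show that $B_{\nabla_\rho}$ is empty. Suppose it is not, and put $n=n_{\nabla_\rho}$, a continuous piecewise linear function.

Inside a Weyl chamber $h_{\nabla_\rho}$ is linear, so $n$ is convex there. Now take a generic point of a wall other than $\alpha^\perp$, between chambers $w$ and $ws_j$, and put $X=\nabla_{\rho-\omega_j}$. Near this point $h_X$ is the linear function $w(\rho-\omega_j)$, and this weight is not orthogonal to $\alpha$. So $\epsilon_X>0$, and (4.4) gives $n=n_X$, which is convex there.

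Generic segments avoid the strata of codimension two, so $n$ is convex on the whole half-space. Choose $\theta$ with $\theta(\alpha)=0$ and $\theta(\alpha_j)>0$ for $j\ne i$. For $(\kappa,\mu)\in B_{\nabla_\rho}$, the weight $\kappa-\mu-\omega$ is congruent modulo $\alpha$ to a weight of $\nabla_\rho^{\rm cl}$. By Step 2 it is not congruent to $\rho$. So $n(-\theta)\le0$ and $n(\theta)<0$. This contradicts $n(0)=0$.

*Step 4: duality.* Let $X=\nabla_{\omega^*}$, the dual of $\Delta_\omega$. Take $\mu\in P_0^+$ with its other coordinates large, and put $\xi=\mu-\omega+\alpha$. By Step 3, $\Lambda_X(\mu,\mu)$ is an isomorphism between two lines.

Its source is spanned by $(x\otimes1)u$. Here $u:\Delta_\mu\to\Delta_\xi\otimes V$ is a generator, and $x\in H_X(\xi,\mu)$ is the mate of a generator $u':\Delta_\omega\otimes\Delta_\xi\to\nabla_\mu$. The image of this element is the mate of $m(u'\otimes1)(1\otimes u)$, which is therefore non-zero. In $\mathcal L_i$ we have $\Delta_\xi\simeq V\otimes Z_{\mu-\delta}$, and $u,u'$ are $\cup,\cap$ up to units and morphisms $\sigma$. By (4.2) this composite is $z'$ times a generator. ∎

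### 4.2 Associativity

From now on we assume (a), (b) or (c) of Theorem 1.1.

**Lemma 4.2.** *We have $\Omega=1$.*

*Proof.* In case (a) the Yang–Baxter equation for the braiding, read on top layers, gives $\Omega=1$.

In general, move $Z_\zeta\otimes Z_{\zeta'}$ across $\cup$, and exchange the two factors either before or after. This gives $\Omega(\zeta,\zeta',\delta)=\Omega(\zeta,\zeta',2\omega)$, that is, $\Omega(\zeta,\zeta',\alpha)=1$.

Next move $Z_\zeta$ across the three relations (4.1). The first gives $d\,(\gamma(\zeta)\gamma'(\zeta)-1)=0$. By Proposition 4.1 the other two give
$$\gamma(\zeta)\gamma'(\zeta)=\Omega(\zeta,\omega,\alpha)=\Omega(\zeta,\omega,\alpha)^{-1}.\tag{4.5}$$

In case (b), $d$ is a unit. Otherwise $\cap$ would induce a non-zero morphism $\nabla_{2\omega}\to\nabla_\delta$ on the special fibre. In case (c), the scalar (4.5) is a square root of $1$ with residue $1$, and $2$ is invertible. In both cases $\Omega(\zeta,\omega,\alpha)=1$.

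Hence $\Omega(\cdot,\cdot,\alpha_i)=1$ for every $i$, and $\Omega$ factors through $\Lambda^3(P/Q)$. This group is zero, because $P/Q$ is generated by two elements. ∎

We now take $m$ associative. In case (a) the braiding $c$ then defines a bicharacter $b$ of $P$, by $m\,c=b(\lambda,\mu)\,m$ on $\nabla_\lambda\otimes\nabla_\mu$.

### 4.3 Identification

Let $q\in R^\times$, and let $\chi$ be a character of $P$ with $\chi(\alpha)=1$, acting on modules through weights. On an object of $\mathrm{Rep}_q(L_i)$, with rank one parameter $q$, put $F^{(n)}=f^{(n)}$ and $E^{(n)}=\chi^ne^{(n)}$. Let $\mathcal M(q,\chi)$ be this category with the tensor product on which $F$ and $E$ act by
$$F\otimes1+\chi K^{-1}\otimes F,\qquad1\otimes E+E\otimes\chi K .$$
This action is the usual one conjugated by a function of the two weights, which also defines the divided powers.

**Proposition 4.3.** *There are $q_i$ and $\chi_i$ and a monoidal equivalence between $\mathcal L_i$ and the subcategory of the derived category of $\mathcal M_i=\mathcal M(q_i,\chi_i)$ generated by the dual Weyl modules with highest weight in $P^+$. It preserves $\Delta_\lambda,\nabla_\lambda,\iota,m,s$. In case (a) one can choose $q_i$ so that*
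$$b(\lambda,\alpha_i)=\chi_i(\lambda)q_i^{\lambda_i},\qquad b(\alpha_i,\lambda)=\chi_i(\lambda)^{-1}q_i^{\lambda_i}.\tag{4.6}$$

*Proof.* Rescale $\cap$ so that $zz'=1$, and choose $q$ with $q+q^{-1}=d$. Define $\chi(\omega)=-z$ and $\chi(\zeta)=\gamma(\zeta)^{-1}$. By (4.5), $\gamma'=\gamma^{-1}$. Simplifying $(1\otimes\cap\otimes1)(\cup\otimes\cup)$ in its two possible ways gives $z\gamma(\delta)=z'$, which says that $\chi(\alpha)=1$.

In $\mathcal M(q,\chi)$, let $v_+=v_\omega$ and $v_-=Fv_+$, and put
$$\cup=v_-\otimes v_+-\chi(\omega)q\,v_+\otimes v_-,\quad\cap(v_-\otimes v_+)=q^{-1},\quad\cap(v_+\otimes v_-)=-\chi(\omega)^{-1}.$$
These satisfy (4.1) and (4.2) with the same scalars.

Call a tensor product of objects $\nabla_{\omega_j}$ a *word*. Each Temperley–Lieb diagram gives a morphism between words, once we fix where the factors $Z_\zeta$ are placed. By (4.1) and (4.2), a composite or tensor product of diagrams is a diagram times a monomial in the above scalars. The monomial is the same in both categories.

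We claim that in both categories the diagrams form a basis. Their number equals the rank, so we need only linear independence over $k$. Since zigzags are invertible, we may bend all strands to one side. So it suffices to show that the cup diagrams form a basis of $\mathrm{Hom}(\Delta_\kappa,V^{\otimes N})$.

Filter $V^{\otimes(N-1)}$ as in Lemma 3.1. The two layers are
$$H_V(\kappa,\xi)\otimes\mathrm{Hom}(\Delta_\xi,V^{\otimes(N-1)}),\qquad \xi=\kappa-\omega,\quad\xi=\kappa-\omega+\alpha .$$
By induction, diagrams whose first strand goes through give a basis of the first layer. The remaining diagrams give $t$ tensored with a basis, where $t=(1\otimes m)(\cup\otimes1)s$. We have $t\ne0$, because $(\cap\otimes1)(1\otimes t)$ is $z'$ times a generator. This proves the claim.

So the two categories of words are monoidally equivalent. By Section 2.3, their homotopy categories are the categories in the statement. The objects $\Delta_\lambda,\nabla_\lambda$ are determined by the subcategories generated by words of bounded weight, so they are preserved. The two products $m$ differ by a 2-cocycle on $P^+$. It is symmetric because the morphisms $\sigma$ agree, so it is removed by rescaling the identifications.

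In case (a), write $c_{V,V}=b(\omega,\omega)(1-t\,{\cup}{\cap})$ with $t\in R$. Naturality with respect to $\cup$ reads
$$b(\omega,\omega)^2\big[(1-td+t^2)(1\otimes\cup)-tz'(\cup\otimes1)\sigma\big]=b(\omega,\delta)(\cup\otimes1)\sigma .$$
So we may take $q=t^{-1}$, and then $b(\omega,\alpha)=q\chi(\omega)$. Comparing naturality with (4.2) gives $b(\zeta,\alpha)=\chi(\zeta)$. Naturality in the other variable gives the second formula of (4.6). ∎

The remaining freedom is to multiply $\cap$ by some $\pi$ with $\pi^2=1$. This replaces $q_i$ by $\pi q_i$ and $\chi_i(\lambda)$ by $\pi^{\lambda_i}\chi_i(\lambda)$.

## 5. Action of the Quantum Group

We transport the divided powers from each $\mathcal M_i$ to $W(X)$, and then compare different vertices.

### 5.1 Divided powers

For $M\in\mathcal M_i$, the map $x\mapsto\bar x=(1\otimes v_\mu^*)x(v_\kappa)$ embeds $H_M(\kappa,\mu)$ in $M_{\kappa-\mu}$, and $\overline{T_\nu x}=\bar x$. If $\kappa_i,\mu_i,\nu_i\ge n$, there are unique morphisms
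$$\phi_i^{(n)}:\Delta_{\kappa+\nu-n\alpha_i}\to\Delta_\kappa\otimes\nabla_\nu,\qquad\psi_i^{(n)}:\nabla_\mu\otimes\Delta_\nu\to\nabla_{\mu+\nu-n\alpha_i}$$
such that $[m|\phi_i^{(n)}]$ induces $F^{(n)}$ and $[\psi_i^{(n)}|s]$ induces $E^{(n)}$ on every $M$.

Indeed, by the presentation of Weyl modules we can define $\phi$ by $\bar\phi=F^{(n)}v_\kappa$, and $\psi$ by $v^*\psi(y\otimes v_\nu)=v_\mu^*(E^{(n)}y)$. The first has the required property. Since $x(v_\kappa)$ is killed by the $E$'s, $(1\otimes v_\mu^*E^{(n)})x(v_\kappa)$ equals $E^{(n)}\bar x$ times a unit depending only on $\mu$ and $n$. We divide $\psi$ by this unit. Uniqueness is seen on $M=\Delta_\kappa\otimes\nabla_\mu^*$ with $x=1\otimes\mathrm{coev}$.

By Section 2.3 and Proposition 4.3, the $\phi_i^{(n)}$ and $\psi_i^{(n)}$ are also morphisms in $D$.

**Proposition 5.1.** *The formulas $F_i^{(n)}=[m|\phi_i^{(n)}]$ and $E_i^{(n)}=[\psi_i^{(n)}|s]$ make $W(X)$ an object of $\mathcal M_i$, naturally in $X$. For $i\ne j$, the operators $E_i^{(a)}$ and $F_j^{(b)}$ commute. On the associated graded of $W(X\otimes X')$, they induce $1\otimes E_i^{(a)}$ and $F_j^{(b)}\otimes1$.*

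*Proof.* We must check compatibility with the $T$'s, independence of $\nu$, and the rank one relations. After composing with suitable $T$'s, each has the form $[\psi|\phi]=0$, with $Y\in D_{\le\Gamma}$ and $\kappa'-\kappa,\mu'-\mu\in\Gamma$. Each holds for all $M\in\mathcal M_i$.

In $\mathcal M_i$, put $Y_0=\Delta_\kappa^*\otimes\Delta_{\kappa'}$, and write $\phi=(1\otimes g)\phi_0$ with $g:Y_0\to Y$ the mate of $\phi$. The identity for $M=\Delta_\kappa\otimes\nabla_\mu^*$ says that $\psi(1\otimes g)=0$.

Compose with $T_\zeta$, where $\zeta\in P_0^+$ has its other coordinates large. Then $Y_0$ lies in $\mathcal L_i$. So $g$ is represented by a morphism $g_1:Y_1\to Y$ in $D_{\le\Gamma}$, and $\phi_0$ by a morphism $\phi_1$. The equalities $\phi=(1\otimes g_1)\phi_1$ and $\psi(1\otimes g_1)=0$ hold in $D$, by Section 2.3. Hence $[\psi|\phi]=[\psi(1\otimes g_1)|\phi_1]=0$ on $H_X$.

Now let $i\ne j$. Compute $F_j^{(b)}$ with $\nu=N\omega_j$ and $E_i^{(a)}$ with $\nu'=a\omega_i$. By Lemma 2.3 in rank one, we can choose $N\ge b$ so that $\Delta_\nu\to\nabla_\nu$ is invertible in $\mathcal L_j$. The two composites have auxiliary objects $\nabla_\nu\otimes\Delta_{\nu'}$ and $\Delta_{\nu'}\otimes\nabla_\nu$. The morphisms $s$ from $\Delta_{\nu+\nu'}$ to these objects are invertible in both $\mathcal L_i$ and $\mathcal L_j$.

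So both composites have the form $[\psi|\phi]$ with $Y=\Delta_{\nu+\nu'}$. In both, $[m|\phi]$ induces $F^{(b)}$ in $\mathcal M_j$, and $[\psi|s]$ induces $E^{(a)}$ in $\mathcal M_i$. By uniqueness they coincide.

The last assertion is Lemma 3.1. ∎

### 5.2 The parameters

Put $\pi_{ij}=\chi_i(\alpha_j)\chi_j(\alpha_i)$.

**Proposition 5.2.** *The choices in Proposition 4.3 can be made so that all $\pi_{ij}=1$ and $q_i=q^{d_i}$ for a single $q\in R^\times$. In case (a), (4.6) remains valid.*

*Proof.* Fix $i\ne j$, and put $\pi=\pi_{ij}$, $a=-\langle\alpha_j,\alpha_i^\vee\rangle$ and $a'=-\langle\alpha_i,\alpha_j^\vee\rangle$. Choose a character $\theta$ with $\theta(\alpha_i)=\chi_i(\alpha_j)$. Then $F_j\theta$ commutes with the operators $\chi_i^{-n}E_i^{(n)}$, and Lemma 2.1 gives
$$\sum_t(-\chi_i(\alpha_j))^{-t}F_i^{(a+1-t)}F_jF_i^{(t)}=0 .$$

Apply this, and then $E_j$, to the top vector $v$ of $W(\nabla_\lambda)$, where $\lambda_i=a+1$ and $\lambda_j=n$. Since $F_i^{(a+1)}v$ is unimodular, we obtain
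$$\sum_{t=0}^{a+1}(-\pi)^{-t}{a+1\brack t}_{q_i}[n+ta']_{q_j}=0.\tag{5.1}$$
This holds for $n\ge0$, hence for all $n\in\mathbb Z$ by the recurrence for quantum integers. If $a=0$ it gives $\pi=1$.

If $a=1$, we claim that
$$\pi^2=1,\qquad\pi(q_i+q_i^{-1})=q_j^{a'}+q_j^{-a'}.\tag{5.2}$$
When $[a']_{q_j}$ is a unit, take $n=-a'$ and $n=0$ in (5.1). This covers case (b), since $[3]_{q_j}=0$ would give a non-zero morphism $\nabla_{3\omega_j}\to\nabla_{3\omega_j-\alpha_j}$.

In case (a), compute $b(\alpha_i,\alpha_j)$ and $b(\alpha_j,\alpha_i)$ by (4.6) at both vertices. This gives $\pi^2=1$ and $q_i=\pi q_j^{a'}$.

In case (c), (5.2) holds in $k$ by case (a). We may assume that $[a']_{q_j}$ vanishes in $k$, so that $q_j^2$ has order $a'=r$ there. Equation (5.1) with $i$ and $j$ exchanged says that
$$1-(q_i+q_i^{-1})x+x^2\quad\text{divides}\quad\prod_{t=0}^{a'}\big(1-\pi^{-1}q_j^{a'-2t}x\big).$$
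The factors with $0<t<a'$ are prime to the quadratic over $k$, hence over $R$. So the quadratic equals the product of the two extreme factors, which is (5.2).

Finally, root the Dynkin diagram at a short simple root, and let $q$ be its parameter. If $i$ follows $j$ on a path from the root, then $a=1$. Treat the vertices in this order, multiplying the cap at $i$ by $\pi_{ij}$. This makes $\pi_{ij}=1$, and by (5.2) we can take $q_i=q_j^{a'}$. In case (a) this is the value prescribed by (4.6). ∎

Order the vertices. Choose characters $A_i$ of $P$ with $A_i(\alpha_j)=\chi_i(\alpha_j)$ for $i<j$, and $A_i(\alpha_j)=1$ for $i\ge j$. Put $B_i=\chi_i/A_i$. Then $A_i(\alpha_j)B_j(\alpha_i)=1$ for all $i,j$. So the operators
$$e_i^{(n)}=E_i^{(n)}A_i^{-n},\qquad f_i^{(n)}=F_i^{(n)}B_i^{-n}$$
satisfy the hypotheses of Lemma 2.2, and **$W$ takes values in $\mathrm{Rep}_q(G)$**.

The same identity lets us choose a function $\tau:P\times P\to R^\times$, equal to $1$ when an argument is $0$, with
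$$\tau(\eta+\alpha_i,\eta')=B_i(\eta')\tau(\eta,\eta'),\qquad \tau(\eta,\eta'+\alpha_i)=A_i(\eta)^{-1}\tau(\eta,\eta').\tag{5.3}$$
Its coboundary is invariant under $Q$ in each variable, so it is a 3-cocycle on $P/Q$. Multiply the identification $W(X)\otimes W(X')\simeq\mathrm{gr}\,W(X\otimes X')$ by $\tau$. Then $f_i^{(n)}$ induces $f_i^{(n)}\otimes1$, and $e_i^{(n)}$ induces $1\otimes e_i^{(n)}$.

## 6. The Rigidity Theorem

We show in turn that $W$ is monoidal, that it is an equivalence, and that it respects braidings.

### 6.1 The tensor structure

Filter $M\otimes N$ by the height of the weight of $N$. The usual action has *leading terms* $f_i^{(n)}\otimes1$ and $1\otimes e_i^{(n)}$: all other terms land at a lower height. An operator is *unipotent* if it preserves total weights and has leading term $1$.

**Lemma 6.1.** *Let $M,N\in\mathrm{Rep}_q(G)$. Any action on $M\otimes N$ with these leading terms is conjugate to the usual one by a unique unipotent $J$. If $M'\subset M$ is a graded summand and $M'\otimes N$ is stable under the $e$'s of both actions, then $J$ preserves it. The same holds for $M\otimes N'$ and the $f$'s.*

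*Proof.* Let $\mathrm{ht}\,\beta>0$, so that some $\beta_i>0$. Let $\partial$ send an element of $\mathrm{End}(M)_\beta$ to the family of its commutators with the $f_j^{(b)}$. Let $\partial'$ send an element of $\mathrm{End}(N)_{-\beta}$ to its commutators with the $e_i^{(a)}$. By Lemma 2.1 over $k$, both maps are split injective. Applied to the first non-zero term of $J-1$, this proves uniqueness.

Suppose the two actions agree in all terms less than $n$ heights below the leading ones, and let $\mathrm{ht}\,\beta=n$. Let $\varphi$ and $\psi$ be the components of the differences of the $f$'s and of the $e$'s, shifted by $(\beta,-\beta)$ from the leading terms.

Consider the relation expressing $e_i^{(a)}f_j^{(b)}-f_j^{(b)}e_i^{(a)}$ through smaller divided powers. Its right side begins at a lower height than its left side. So subtracting the relations for the two actions gives $(1\otimes\partial')\varphi=(\partial\otimes1)\psi$.

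Since $\partial$ and $\partial'$ are split injective, there is $\theta\in\mathrm{End}(M)_\beta\otimes\mathrm{End}(N)_{-\beta}$ with $\varphi=(\partial\otimes1)\theta$ and $\psi=(1\otimes\partial')\theta$. Conjugation by $1+\theta$ removes these differences. The process ends after finitely many steps.

The element $\theta$ is obtained from $\psi$ by a map acting only on $\mathrm{End}(N)$. So it preserves $M'\otimes N$ whenever $\psi$ does. The case of $M\otimes N'$ is symmetric. ∎

For $X,X'\in\mathcal T$ we thus obtain a unique filtered isomorphism of modules
$$J:W(X)\otimes W(X')\to W(X\otimes X')$$
inducing the identification of Section 5.2. It is natural, by the uniqueness argument.

**Proposition 6.2.** *The pair $(W,J)$ is a monoidal functor $\mathcal T\to\mathrm{Rep}_q(G)^\Phi$, where $\Phi$ is the coboundary of $\tau$.*

*Proof.* The module $W(X\otimes X'\otimes X'')$ has two filtrations. One comes from truncating $X'\otimes X''\otimes\nabla_\mu$ and gives $e$-stable subspaces, on which the height of the $X$-weight is bounded below. The other comes from truncating $X''\otimes\nabla_\mu$ and gives $f$-stable subspaces, on which the height of the $X''$-weight is bounded above.

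Truncation is exact. So each filtration induces on the layers of the other the filtration of Lemma 3.1, and the two have a common splitting. By the last part of Lemma 6.1, both $J(J\otimes1)$ and $J(1\otimes J)$ respect both filtrations. On the double associated graded they differ by $\Phi$.

After division by $\Phi$, their ratio is a module automorphism $1+\Theta$. Each component of $\Theta$ raises the $X$-height by some $a\ge0$ and lowers the $X''$-height by some $a''\ge0$, with $a+a''>0$. The components with $a+a''$ minimal commute with all $f_i^{(n)}\otimes1\otimes1$ and $1\otimes1\otimes e_i^{(n)}$. They vanish by Lemma 2.1, so $\Theta=0$. ∎

### 6.2 The equivalence

Extend $W$ termwise to $D$. On $\nabla$-filtered objects this agrees with the earlier definition. By duality, $W(\Delta_\lambda)\simeq W(\nabla_{\lambda^*})^*$ is also concentrated in degree zero. A character does not determine a module here, so an argument is needed to identify $W(\nabla_\lambda)$.

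**Proposition 6.3.** *The canonical morphism $W(\nabla_\lambda)\to\nabla^q_\lambda$ is an isomorphism.*

*Proof.* We may assume $R=k$. Since all $W(\Delta_\lambda)$ and $W(\nabla_\lambda)$ lie in degree zero, $W$ is exact on the heart of $D$.

We first show that $W(\nabla_\nu)$ has no invariant vector $y\ne0$ when $\nu\ne0$. Represent $y$ by $x:\Delta_\mu\to\nabla_\nu\otimes\nabla_\mu$, with $\mu$ deep and as in Lemma 2.3. By their characters, $W(\Delta_\mu)$ and $W(\nabla_\mu)$ are both the simple module $\nabla_\mu^q$. By Lemma 3.1, the coefficient of $v_\mu$ in $J^{-1}W(x)v_\mu$ is a unit multiple of $y$. So $J^{-1}W(x)$ is a unit multiple of $y\otimes\mathrm{id}$.

Let $g:\Delta_\mu\otimes\nabla_\mu^*\to\nabla_\nu$ be the mate of $x$. The image of $W(g)$ is then $ky$, which has weight zero. But $g\neq0$, so its image contains the socle of $\nabla_\nu$, which is the image of $\iota$. By exactness the image of $W(g)$ has a vector of weight $\nu$. This is a contradiction.

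Now argue by induction on $\mathrm{ht}\,\lambda$. A non-zero kernel would contain a singular vector of some weight $\eta<\lambda$. By induction and duality, $\Delta_\eta^q=W(\Delta_\eta)$. So $W(\nabla_\lambda\otimes\nabla_{\eta^*})$ has a non-zero invariant. But this module is filtered by modules $W(\nabla_\nu)$ with $\nu\ne0$, a contradiction. The morphism is therefore injective, and it is bijective by dimension. ∎

Thus $W$ preserves $\Delta_\lambda$ and $\nabla_\lambda$, and induces isomorphisms on all $\mathrm{Hom}(\Delta_\lambda,\nabla_\mu[n])$. So it is fully faithful from $D$ to the derived category of modules, and it identifies $\nabla$-filtered objects, and $\Delta$-filtered objects, on the two sides. An object of $D$ with both filtrations has no morphisms of positive degree to or from $\mathcal T$, so it belongs to $\mathcal T$. Hence
$$W:\mathcal T\xrightarrow{\ \sim\ }\mathrm{Tilt}_q(G)^\Phi .$$

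### 6.3 Braidings

In case (a), transport the braiding $c$ to $\mathrm{Tilt}_q(G)^\Phi$ and its homotopy category. On $v_\lambda\otimes v_\mu$ it is the flip multiplied by $b(\lambda,\mu)\tau(\lambda,\mu)/\tau(\mu,\lambda)$. By (4.6) and (5.3), this scalar equals $\Psi(\lambda,\mu)q^{(\lambda,\mu)}$ for a function $\Psi$ on $(P/Q)^2$.

The family $\Psi\mathcal R$ satisfies the hexagon identities up to scalars depending only on classes in $P/Q$. It satisfies them exactly on top vectors, where it agrees with $c$. So it is a braiding, and the next lemma completes the proof of Theorem 1.1.

**Lemma 6.4.** *A braiding $c$ on $\mathrm{Tilt}_q(G)^\Phi$ is determined by its values on the vectors $v_\lambda\otimes v_\mu$.*

*Proof.* Let $X$ be tilting, and put $k_\nu(x)=(1\otimes v_\nu^*)c(v_\nu\otimes x)$. For $x\in X_\eta$ and deep $\mu$, choose a singular vector $w=x\otimes v_\mu+\cdots$ in $X\otimes\nabla_\mu^q$. By naturality, $c(v_\nu\otimes w)$ is a known unit multiple of $w\otimes v_\nu$. Expand by the hexagon identity and take the coefficient of $v_\mu\otimes v_\nu$. This shows that $k_\nu$ acts on $X_\eta$ by a known unit.

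The map $x\mapsto c(v_\nu\otimes x)\in X\otimes\nabla^q_\nu$ commutes with the $e$'s, so it is determined by $k_\nu$.

To pass to $\Delta^q_\nu$, choose $\nu'$ with $\Delta^q_{\nu+\nu'}\simeq\nabla^q_{\nu+\nu'}$. Then $c(v_\nu\otimes v_{\nu'}\otimes x)$ is determined in $X\otimes\Delta_\nu^q\otimes\Delta^q_{\nu'}$. Applying $v_{\nu'}^*$ and the hexagon identity determines $c(v_\nu\otimes k_{\nu'}x)$ in $X\otimes\Delta^q_\nu$.

Since $v_\nu\otimes X$ generates $\Delta^q_\nu\otimes X$, the braiding of $\Delta^q_\nu$ with $X$ is determined. So is that of $\Delta^q_\nu\otimes\Delta^q_\mu$, and every tilting module is a quotient of a sum of these. ∎

## 7. Consequences for Langlands Interpolation

Over a field, Theorem 1.1 characterizes the abelian category itself.

**Corollary 7.1.** *Let $\mathcal C$ be a rigid monoidal highest weight category with weight poset $P^+$ over an algebraically closed field of any characteristic. Suppose it satisfies axioms 3 and 4 of Definition 2.4, and that it is braided or tame. Then $\mathcal C\simeq\mathrm{Rep}_q(G)^\Phi$ for some $q$ and $\Phi$.*

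*Proof.* The tilting objects form a category $\mathcal T$ of type $G$, and $K^b(\mathcal T)\simeq D^b(\mathcal C)$ monoidally. The equivalence of Theorem 1.1 preserves standard and costandard objects, hence the hearts. ∎

Let $R_0$ be a complete noetherian local ring, and let $q_0$ be a unit of its residue field. A *deformation* of $\mathrm{Tilt}_{q_0}(G)$ is an $R_0$-linear monoidal category, with the same objects and finite free morphism modules, that reduces to it.

**Corollary 7.2.** *Suppose that $2r\in R_0^\times$, or that the deformation is braided. Then, after a faithfully flat extension of scalars, the deformation is equivalent to $\mathrm{Tilt}_q(G)^\Phi$ for a single parameter $q$.*

*Proof.* Duals lift, since lifts of the zigzag morphisms are invertible. Idempotents lift by completeness. The complexes $\Delta_\lambda$ and $\nabla_\lambda$ lift uniquely, because they have no self-extensions of degree $1$ or $2$.

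A bounded complex of finite free modules whose reduction has cohomology only in degree zero has the same property, and its cohomology is free. Applied to morphism complexes out of the $\Delta_\lambda$, this shows that the axioms of Definition 2.4 persist. The special fibre is braided after extension of scalars, so case (a) or (c) of Theorem 1.1 applies. ∎

Take $R_0=\mathbb C[[h,h']]$, with $q_0=1$ or $q_0=\varepsilon$. The class of $\Phi$ then lies in a finite group. So any two-parameter deformation of the tensor category at either point depends on $h$ and $h'$ only through one function $q(h,h')$. If it is braided, its braiding on homogeneous objects is a scalar multiple of the Drinfeld–Jimbo $R$-matrix.

On a formal curve through $\varepsilon$ there are two possibilities. Either $q$ is constant, and the family is trivial. Or $q$ is not a root of unity, and the generic fibre is semisimple with the fusion rules of $G$. So a second parameter cannot quantize the Frobenius copy of the Langlands dual group while $q$ stays at $\varepsilon$. For tensor structures that deform Lusztig's, this determines the answer to the question of [Bo], in every finite type.

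## Directions for Research

The small cases without a braiding remain open, and they may be real exceptions. In type $B_2$, equations (5.1) have the further solution $q_1=q_2=\pi_{12}=\sqrt{-1}$, which comes from no $\mathrm{Rep}_q(G)^\Phi$. We have not shown that a category realizes it. Quotients of Liu's Yang–Baxter planar algebra [Li] at circle value zero are natural candidates.

It would also be interesting to treat Kac–Moody algebras and quantum affine algebras. Propositions 3.2 and 4.1 use polynomial growth and finite weight polytopes, so both would need new proofs.
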